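\documentclass[]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BM}{\overline{M}}
\newcommand{\BP}{\overline{P}}
\newcommand{\BU}{\overline{U}}
\newcommand{\TX}{\widetilde{X}}
\newcommand{\OO}{\mathcal O}
\newcommand{\BEff}{\overline{\operatorname{Eff}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}

\title[Non-polyhedral effective cones]{Non-polyhedral effective cones of universal Jacobians, Kontsevich spaces and Severi varieties}
\author{Claude}
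\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq 4$, we prove that the pseudo-effective cone of the compactified universal Jacobian of genus $g$ is not polyhedral. The same holds for universal moduli spaces of vector bundles, for moduli spaces of curves with at least $g$ unordered points, and for Kontsevich spaces and Severi varieties of large degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\BP_{d,g}$ be Caporaso's compactification \cite{Caporaso} of the moduli space of pairs consisting of a smooth complex curve of genus $g$ and a line bundle of degree $d$. Its divisor classes were determined by Melo and Viviani \cite{MeloViviani}, and its Kodaira dimension was studied by Farkas and Verra \cite{FarkasVerra} and by Bini, Fontanari and Viviani \cite{BFV}. The next invariant of its birational geometry is the cone $\BEff(\BP_{d,g})$ of pseudo-effective divisors, and the first thing to decide is whether finitely many classes span it.

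For curves with ordered marked points such finiteness is known to fail. Chen and Coskun \cite{ChenCoskun} found infinitely many extremal divisors on $\BM_{1,n}$ for $n\geq 3$. Mullane did the same for $g\geq 2$ and $n\geq g+1$ \cite{Mullane17}, and later proved that $\BEff(\BM_{g,n})$ is not polyhedral whenever $g,n\geq 2$ \cite{Mullane21}. For genus zero see \cite{CLTU, Braun}, and for a recent overview see \cite[Section 1]{Choi}. These results need not survive when the ordering is forgotten. Indeed, the effective cone of $\BM_{g,n}/\mathfrak S_n$ is polyhedral for $g=0$ \cite{KeelMcKernan} and for $g=1$ \cite[Theorem 5.1]{ChenCoskun}. So is that of the unpointed Kontsevich space $\BM_{0}(\bbP^r,d)$ for $r\geq d$ \cite{CHS}.

In this paper we show that the analogous spaces in higher genus behave in the opposite way. Some of them are not $\bbQ$-factorial, so we use Weil divisors throughout, see Section~\ref{sec:cones}.

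\begin{theorem}
\label{thm:main}
Let $g\geq 4$. Then $\BEff(\BP_{d,g})$ is not polyhedral for any $d$. The same is true for the normalization of each of the following spaces:
\begin{enumerate}
\item Pandharipande's universal moduli space $\BU_g(d,r)$ of semistable sheaves of degree $d$ and rank $r$, for all $d$ and all $r\geq 1$;
\item the quotient $\BM_{g,n}/G$, for $n\geq g$ and any subgroup $G\subset \mathfrak S_n$;
\item the main component of $\BM_g(\bbP^r,d)$, for $r\geq 1$ and $d\geq g+1$;
\item the Severi variety of plane curves of genus $g$ and degree $d\geq 2g+1$;
\item the component of the Hilbert scheme that contains the smooth curves of genus $g$ and degree $d\geq 2g+1$ in $\bbP^r$, for $r\geq 4$.
\end{enumerate}
In each case the cone has infinitely many extremal rays. In particular, none of these varieties is a Mori dream space.
\end{theorem}

All of these spaces dominate the universal Jacobian, and we deduce Theorem~\ref{thm:main} from a statement about degenerating abelian varieties. Let $S$ be a smooth quasi-projective variety, $\Delta\subset S$ a smooth prime divisor and $S^\circ = S\setminus \Delta$. Let $\pi: A\to S$ be a semi-abelian scheme with connected fibers. Assume that $A^\circ = \pi^{-1}(S^\circ)$ is a principally polarized abelian scheme and that the fibers over $\Delta$ are not compact. Consider the conditions:
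\begin{itemize}
\item[(H1)] Every plurisubharmonic function on $S^\circ$ is constant.
\item[(H2)] Every non-zero element of $H^1(A_s,\bbZ)$ has an infinite orbit under $\pi_1(S^\circ,s)$.
\end{itemize}

\begin{theorem}
\label{thm:criterion}
Assume \textup{(H1)} and \textup{(H2)}. Let $X$ be a normal projective variety, $V\subset X$ an open subset and $f: V\to A$ a morphism such that
\begin{itemize}
\item[(a)] $f^{-1}(A^\circ)$ is the complement of a closed subset of codimension at least two in a normal variety $V'$, and $f$ extends to a proper surjective morphism $V'\to A^\circ$;
\item[(b)] the image of $f$ meets $\pi^{-1}(\Delta)$.
\end{itemize}
Then $\BEff(X)$ is not polyhedral.
\end{theorem}

Condition (H1) cannot be dropped, as a very general elliptic K3 surface with a section shows. The proof involves three classes on $A$: the normalized theta class $\theta$, the Hodge class $\lambda$ and the boundary class $\delta$. We first construct effective divisors $D_{\bf a}$ of class $m\theta + k\lambda - b\delta$ with $b/k$ arbitrarily large. If the cone were polyhedral, they would force $\theta - \epsilon\delta$ to be pseudo-effective on $V$ for some $\epsilon>0$. We then exclude this by proving that $\theta$ has only one semipositive metric over $S^\circ$, up to scale. The argument does not identify the extremal rays, and it leaves the polyhedrality of $\BEff(\BM_g)$ open.

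The divisor $D_{\bf a}$ is the locus of points $z$ whose multiples $a_1z,\ldots,a_Nz$ impose dependent conditions on theta functions of a given level. Divisors defined through the group law, with class quadratic in a vector of integers, were used to disprove polyhedrality in \cite{ChenCoskun, Mullane17}. Examining a cone near a single boundary ray, rather than listing extremal divisors, is the method of \cite{Mullane21}. Determinants of evaluation maps are a standard source of lower bounds in Arakelov theory \cite{Faltings}, and the use of multiples of a point to compare its height with the discriminant is due to Hindry and Silverman \cite{HindrySilverman}. The degeneracy of the curvature of $\theta$ along the Betti foliation goes back to Mok \cite{Mok}, and ergodicity was used to prove the uniqueness of positive currents, in a different setting, by Sibony, Soldatenkov and Verbitsky \cite{SSV}. A related failure of finite generation, for rings of Siegel--Jacobi forms, is proved in \cite{BBHJ}.

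In Section~\ref{sec:prelim} we fix our conventions on cones and collect facts about theta functions. Section~\ref{sec:divisors} introduces $D_{\bf a}$ and estimates its class. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:rigid}, and its hypotheses are verified for the spaces of Theorem~\ref{thm:main} in Section~\ref{sec:moduli}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on cones and theta functions}
\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work over $\bbC$ and abbreviate plurisubharmonic to psh. We use two extension theorems of Grauert and Remmert \cite{GrauertRemmert}. On a normal complex space, a psh function defined outside a nowhere dense analytic subset $Z$ extends to a psh function if it is locally bounded above near $Z$. It always extends if $Z$ has codimension at least two.

\subsection{Cones of Weil divisors}
\label{sec:cones}

Let $X$ be a normal projective variety of dimension $n\geq 2$. Take a resolution $\rho: \TX\to X$ obtained by successive blow-ups over the singular locus. Let $N(X)$ be the quotient of $N^1(\TX)_{\bbR}$ by the span of the exceptional divisors. A Weil divisor on $X$ has a class in $N(X)$, that of its strict transform. We define $\BEff(X)\subset N(X)$ to be the closed cone generated by the effective Weil divisors. When $X$ is $\bbQ$-factorial, this is the usual pseudo-effective cone.

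\begin{lemma}
\label{lem:lift}
Every class in $\BEff(X)$ is the image of a pseudo-effective class on $\TX$. Moreover, $\BEff(X)$ contains no line.
\end{lemma}

\begin{proof}
Choose an ample class $H$ on $X$ and an effective exceptional divisor $E$ such that $H' = \rho^*H - E$ is ample. The strict transform $D$ of an effective divisor has no component in common with $E$. Hence
$$ \big((\rho^*H)^{n-1} - H'^{\,n-1}\big)\cdot D = \sum_{i=0}^{n-2} (\rho^*H)^i\cdot H'^{\,n-2-i}\cdot E\cdot D \geq 0. $$
Intersection with $(\rho^*H)^{n-1}$ is a linear function on $N(X)$. So if a sequence of effective $\bbR$-divisors converges in $N(X)$, their strict transforms have bounded $H'$-degree, and a subsequence converges in $N^1(\TX)_{\bbR}$. The inequality also shows that this linear function is positive on $\BEff(X)\setminus\{0\}$.
\end{proof}

Let $V$ be a non-empty open subset of the smooth locus of $X$. Write $N(V)$ for the quotient of $N^1(\TX)_{\bbR}$ by the span of the divisors contained in $\TX\setminus V$. Every line bundle on $V$ extends to $\TX$ and has a well-defined class in $N(V)$. We denote by $\BEff(X)|_V$ the image of $\BEff(X)$ in $N(V)$. It contains the class of every effective divisor on $V$.

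\subsection{Theta functions over $S^\circ$}
\label{sec:theta}

From now on $\pi: A\to S$ is as in the introduction and has relative dimension $g$. Let $L$ be the pullback of the Poincar\'e bundle to $A^\circ$ along the graph of the polarization. It is symmetric, it induces twice the polarization, and it is rigidified along the zero section. Since $\pi^{-1}(\Delta)$ is a prime divisor in the smooth variety $A$, there is a unique extension of $L$ to a rigidified line bundle on $A$. By uniqueness, the canonical isomorphisms $[a]^*L\cong L^{a^2}$ hold on all of $A$. We write $\theta$ for the class of $L$, $\lambda$ for the determinant of the Hodge bundle, and $\delta$ for the class of $\pi^{-1}(\Delta)$. The same letters denote their pullbacks.

The following description is classical, see \cite{BirkenhakeLange}. A local choice of symplectic basis identifies $A_s$ with $\bbC^g/(\bbZ^g + \tau\bbZ^g)$, where $\tau = \tau(s)$ is holomorphic. Put $Y = \Imm \tau$, and $y = \Imm z$ for $z\in\bbC^g$. The pullback of $L$ to $\bbC^g$ has a $\bbZ^g$-invariant frame $e$ that agrees with the rigidification at $z=0$, and in which the sections of $L^\ell$ are the theta functions of level $2\ell$. The isomorphism $[a]^*L\cong L^{a^2}$ sends $e(az)$ to $e(z)^{a^2}$. The formula
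\begin{equation}
\label{eq:metric}
-\log\|e\| = 2\pi\, y^tY^{-1}y \geq 0
\end{equation}
defines a smooth metric on $L|_{A^\circ}$ that does not depend on the choices.

For $\ell\geq 1$ the vector bundle $W_\ell = \pi_*(L^\ell|_{A^\circ})$ has rank $N = (2\ell)^g$. A local frame is given by the functions
$$ \vartheta_\mu(\tau,z) = \sum_{n\equiv \mu \bmod 2\ell} \exp\Big(\frac{\pi i}{2\ell}\, n^t\tau n + 2\pi i\, n^tz\Big), \qquad \mu\in(\bbZ/2\ell)^g. $$
They are orthogonal for the $L^2$-metric defined by \eqref{eq:metric} and the Haar probability measure. If $dz = dz_1\wedge\cdots\wedge dz_g$ and $\lambda$ carries the Hodge metric, then
\begin{equation}
\label{eq:norms}
\|\vartheta_\mu\|^2 = \det(4\ell Y)^{-1/2}, \qquad \|dz\|^2 = \det(2Y).
\end{equation}
We also need the algebraic form of the transformation law for theta functions \cite[Theorem I.5.1]{FaltingsChai}:
\begin{equation}
\label{eq:key}
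(\det W_\ell)^{2}\otimes\lambda^{N} \ \mbox{is a torsion element of}\ \Pic(S^\circ).
\end{equation}

\subsection{Theta functions near $\Delta$}

Take a small polydisc $\Omega\subset S$ centered at a point of $\Delta$, with $\Delta = \{t=0\}$, and put $\Omega^* = \Omega\setminus\Delta$. We recall the standard uniformization of a semi-abelian degeneration, see \cite{Namikawa, FaltingsChai}, and \cite[Chapter III]{Fay} for Jacobians. In a suitable symplectic basis,
$$ \tau = \frac{\log t}{2\pi i}\,B + \tau_0, \qquad B = \begin{pmatrix} 0 & 0\\ 0 & B'\end{pmatrix}. $$
Here $B'$ is a positive definite integer matrix of positive size, $\tau_0$ is holomorphic on $\Omega$, and the upper left block of $\Imm\tau_0$ is positive definite. The uniformization extends to a surjective local biholomorphism $\bbC^g\times\Omega\to A|_\Omega$. In particular, $dz$ generates $\lambda$ on $\Omega$. Let $\kappa>0$ be the smallest eigenvalue of $B'$.

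\begin{lemma}
\label{lem:frame}
The frame $e$ extends to a frame of the pullback of $L$ to $\bbC^g\times\Omega$.
\end{lemma}

\begin{proof}
Replacing $\tau$ by $\tau+B$ does not change the factor of automorphy of level two, so $e$ is single-valued on $\bbC^g\times\Omega^*$. Choose any frame $e'$ on $\bbC^g\times\Omega$ that agrees with the rigidification at $z=0$. Then $e = \exp(v)e'$, where $v$ is holomorphic on $\bbC^g\times\Omega^*$ and vanishes at $z=0$. Since $[2]^*L\cong L^4$ on $A$, the function $w(z) = v(2z) - 4v(z)$ is holomorphic on $\bbC^g\times\Omega$. The homogeneous parts in $z$ satisfy $w_j = (2^j-4)v_j$. Hence $v - v_2$ is holomorphic on $\bbC^g\times\Omega$. Finally, the $\bbZ^g$-invariance of $e$ shows that the $z$-derivatives of $v(z+m) - v(z)$ are holomorphic on $\bbC^g\times\Omega$ for $m\in\bbZ^g$. Therefore the coefficients of the quadratic form $v_2$ are holomorphic on $\Omega$ as well.
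\end{proof}

\begin{lemma}
\label{lem:decay}
There are numbers $b_\mu\geq 0$ with $\sum_\mu b_\mu\geq \kappa\ell N/64$ such that $\vartheta_\mu = O(|t|^{b_\mu})$ near the center of $\Omega$, uniformly for $z$ in any compact set.
\end{lemma}

\begin{proof}
The matrix $\Imm\tau_0 + RB$ is positive definite for large $R$. So near the center of $\Omega$ there is a constant $c>0$ such that
$$ Y \geq -\frac{\log|t|}{4\pi}\,B + cI. $$
The term of $\vartheta_\mu$ indexed by $n$ is then bounded by
$$ |t|^{n^tBn/8\ell}\exp\Big(-\frac{\pi c}{2\ell}|n|^2 + 2\pi|n||y|\Big). $$
Thus we may take for $b_\mu$ the minimum of $n^tBn/8\ell$ over $n\equiv\mu$. We have $n^tBn\geq\kappa n_g^2$. For at least half of the classes $\mu$, every $n\equiv\mu$ satisfies $|n_g|\geq\ell/2$, and for those classes $b_\mu\geq\kappa\ell/32$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometry of $D_{\bf a}$}
\label{sec:divisors}
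%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $\ell\geq 1$ and let $N = (2\ell)^g$. For ${\bf a} = (a_1,\ldots,a_N)\in\bbZ^N$ put $|{\bf a}|^2 = \sum_j a_j^2$. Evaluation at the points $a_jz$ gives a map of vector bundles of rank $N$ on $A^\circ$,
$$ \pi^*W_\ell \longrightarrow \bigoplus_{j=1}^N [a_j]^*L^\ell \cong \bigoplus_{j=1}^N L^{\ell a_j^2}. $$
Its determinant $\sigma_{\bf a}$ is an algebraic section of $L^{\ell|{\bf a}|^2}\otimes(\det W_\ell)^{-1}$. In the frames of Section~\ref{sec:theta} it is the function
$$ \det\big(\vartheta_\mu(\tau,a_jz)\big)_{\mu,j}. $$
Call ${\bf a}$ \emph{admissible} if $\sigma_{\bf a}\neq 0$. In that case we let $D_{\bf a}$ be the closure in $A$ of the divisor of $\sigma_{\bf a}$.

\subsection{Existence of $D_{\bf a}$}

\begin{lemma}
\label{lem:admissible}
Admissible vectors exist for every $\ell$. If ${\bf a}$ is admissible, then so is $q{\bf a}$ for every integer $q\geq 1$.
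\end{lemma}

\begin{proof}
Choose $s\in S^\circ$ and a point $z\in A_s$ whose multiples are dense. No non-zero section of $L^\ell|_{A_s}$ vanishes at all of them. Hence the evaluations at these multiples span $H^0(A_s,L^\ell)^\vee$, and $N$ of them form a basis. The second claim holds because $\sigma_{q{\bf a}} = [q]^*\sigma_{\bf a}$.
\end{proof}

\subsection{Divisor class of $D_{\bf a}$}

The point of the next estimate is that only the coefficient of $\theta$ involves the size of ${\bf a}$, over which we have no control.

\begin{proposition}
\label{prop:class}
Assume \textup{(H1)}, and let ${\bf a}$ be admissible. In $\Pic(A)\otimes\bbQ$ we have
$$ D_{\bf a} = \ell|{\bf a}|^2\,\theta + \frac{N}{2}\,\lambda - b\,\delta \qquad\mbox{with}\qquad b\geq \frac{\kappa\ell N}{64}. $$
\end{proposition}

\begin{proof}
By \eqref{eq:key} there is a nowhere vanishing algebraic section $\iota$ of $((\det W_\ell)^2\otimes\lambda^N)^{M}$ on $S^\circ$, for some $M\geq 1$. Locally write
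$$ \iota = h\cdot\Big(\big(\textstyle\bigwedge_\mu\vartheta_\mu\big)^2\otimes (dz)^N\Big)^{M}. $$
By \eqref{eq:norms} the powers of $\det Y$ cancel in the norm of the frame on the right. So $|h|$ is a fixed constant times $\|\iota\|$. It follows that $\log|h|$ is a globally defined pluriharmonic function on $S^\circ$, and by (H1) it is constant.

The product $\sigma_{\bf a}^{2M}\otimes\iota$ is a rational section of $(L^{2\ell|{\bf a}|^2}\otimes\lambda^N)^M$ on $A$. Its divisor is $2MD_{\bf a} + 2Mb\,\pi^{-1}(\Delta)$ for some $b\in\bbQ$. With respect to $e$ and $dz$ it is given by
$$ h\cdot\det\big(\vartheta_\mu(\tau,a_jz)\big)^{2M}. $$
Both $e$ and $dz$ remain frames along $t=0$, the first by Lemma~\ref{lem:frame}. By Lemma~\ref{lem:decay}, the row of the matrix indexed by $\mu$ is $O(|t|^{b_\mu})$. Hence $b\geq\sum_\mu b_\mu$.
\end{proof}

\begin{corollary}
\label{cor:tangent}
Assume \textup{(H1)}. In the real vector space with basis $\theta,\lambda,\delta$, let $K$ be a polyhedral cone containing $\delta$ and all the expressions for the divisors $D_{\bf a}$ in Proposition~\ref{prop:class}, for all $\ell$. Then $\theta-\epsilon\delta\in K$ for some $\epsilon>0$.
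\end{corollary}

\begin{proof}
Adding a multiple of $\delta$ to $D_{\bf a}$, we see that $K$ contains
\begin{equation}
\label{eq:classes}
\frac{2\ell|{\bf a}|^2}{N}\,\theta + \lambda - \frac{\kappa\ell}{32}\,\delta
\end{equation}
for every $\ell$ and every admissible ${\bf a}$. Replacing ${\bf a}$ by $q{\bf a}$ and letting $q\to\infty$ gives $\theta\in K$.

Write $K$ as the intersection of finitely many half-spaces $u_i\geq 0$. Suppose that $u_i(\theta) = 0$. Then \eqref{eq:classes} yields $32\,u_i(\lambda)\geq\kappa\ell\,u_i(\delta)\geq 0$ for all $\ell$, so $u_i(\delta) = 0$. Each of the remaining $u_i$ is positive at $\theta$. Therefore $\theta-\epsilon\delta$ satisfies all the inequalities when $\epsilon$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of $\theta$}
\label{sec:rigid}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assume (H1) and (H2) and prove Theorem~\ref{thm:criterion}. Consider a connected normal complex space with a holomorphic map to $A^\circ$. A function $\varphi\not\equiv-\infty$ on it is called \emph{$\theta$-psh} if $\varphi + 2\pi\,y^tY^{-1}y$ is psh in the local coordinates of Section~\ref{sec:theta}. Equivalently, $\exp(-\varphi)\|\cdot\|$ is a singular metric with semipositive curvature on the pullback of $L$.

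We begin with $A^\circ$ itself.

\subsection{Semipositive metrics on $A^\circ$}

\begin{proposition}
\label{prop:rigid}
Every $\theta$-psh function $\varphi$ on $A^\circ$ is constant.
\end{proposition}

\begin{proof}
Let $T = \bbR^{2g}/\bbZ^{2g}$ and let $\widetilde S$ be the universal cover of $S^\circ$. For $x = (\alpha,\beta)\in T$, the formula $z = \alpha+\tau(s)\beta$ defines a holomorphic section over $\widetilde S$. These sections identify the pullback of $A^\circ$ with $\widetilde S\times T$ as a smooth manifold. Along each of them $y^tY^{-1}y = \beta^tY\beta$ is pluriharmonic. Hence for every $x$ the function $\varphi(\cdot,x)$ is psh on $\widetilde S$ or identically $-\infty$.

Put $u = \exp(\varphi)$. It is non-negative, upper semicontinuous and locally bounded, and both $u(\cdot,x)$ and $u(\cdot,x)^2$ are psh for every $x$. For $p = 1,2$ define
$$ F_p(s) = \int_T u(s,x)^p\,dx. $$
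Monodromy preserves the Haar measure, so $F_p$ is a function on $S^\circ$. It is upper semicontinuous by Fatou's lemma and satisfies the sub-mean value inequality on discs by Fubini's theorem. Thus $F_p$ is psh, and by (H1) it is constant.

Let $\chi\geq 0$ be a test function supported in a coordinate ball of $\widetilde S$, and let $\nabla^2$ be the Euclidean Laplacian of that ball. Then
$$ \int_T\Big(\int u(s,x)^p\,\nabla^2\chi\,ds\Big)dx = \int F_p\,\nabla^2\chi\,ds = 0. $$
The inner integral on the left is non-negative, so it vanishes for almost every $x$. Using countably many $\chi$, we find that for almost every $x$ both $u(\cdot,x)$ and $u(\cdot,x)^2$ are harmonic on each ball of a covering of $\widetilde S$. For such $x$ we have $2|\nabla u|^2 = \nabla^2(u^2) - 2u\nabla^2u = 0$. Consequently $u(s,x) = u_0(x)$ for all $s$ and almost every $x$.

The bounded measurable function $u_0$ is invariant under monodromy. Its Fourier coefficients are indexed by $H^1(A_s,\bbZ)$, are constant on monodromy orbits and are square summable. By (H2) all of them vanish except the constant term. So $\varphi$ is constant almost everywhere. Being locally the sum of a psh function and a smooth function, it is constant.
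\end{proof}

\begin{corollary}
\label{cor:bounded}
Let $V'$ be a normal variety and $V'\to A^\circ$ a proper surjective morphism. Then every $\theta$-psh function $\varphi$ on $V'$ is bounded below on a dense Zariski open subset.
\end{corollary}

\begin{proof}
After passing to a resolution we may assume that $V'$ is smooth. Choose a dense Zariski open set $A_1\subset A^\circ$ over which the morphism is smooth, and let $k$ be the number of connected components of its fibers there. The function $\varphi$ is psh or $-\infty$ on each of these compact manifolds, hence constant on it. Locally on $A_1$ we obtain functions $\varphi_1,\ldots,\varphi_k$. They are $\theta$-psh, being restrictions of $\varphi$ to local sections.

Their maximum and their mean are $\theta$-psh functions defined on all of $A_1$. By properness they are locally bounded above near $A^\circ\setminus A_1$, so they extend to $A^\circ$. By Proposition~\ref{prop:rigid} they are constants $c_1$ and $c_2$, respectively. Hence $\varphi\geq kc_2-(k-1)c_1$ over $A_1$.
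\end{proof}

\subsection{The cone of $X$}

Let $X$, $V$ and $f$ be as in Theorem~\ref{thm:criterion}. By (b), the inverse image of $\Delta$ in $V$ is a non-empty Cartier divisor, so it meets the smooth locus. We may therefore replace $V$ by its smooth locus without affecting (a) or (b).

\begin{proposition}
\label{prop:notpsef}
For $\epsilon>0$, the class $\theta-\epsilon\delta$ does not lie in $\BEff(X)|_V$.
\end{proposition}

\begin{proof}
Suppose that it does. Extend $f^*L$ to a line bundle $\widetilde L$ on $\TX$, and let $\widetilde\Delta$ be the closure in $\TX$ of the divisor $f^*\pi^*\Delta$. By Lemma~\ref{lem:lift} there is an $\bbR$-divisor $Z$ supported outside $V$ such that $\widetilde L-\epsilon\widetilde\Delta+Z$ is pseudo-effective. A pseudo-effective class contains a closed positive $(1,1)$-current \cite{Demailly}. Call it $R$. By the $\partial\bar\partial$-lemma, $R+\epsilon[\widetilde\Delta]-[Z]$ is the first Chern current of a singular metric on $\widetilde L$. On $V$, minus the logarithm of the norm of a local frame has the form
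$$ \Phi = \Psi+\epsilon\log|t|, $$
where $\Psi$ is psh and $t$ is the pullback of a local equation of $\Delta$.

Over $A^\circ$ write this metric as $\exp(-\varphi)\|\cdot\|$. Then $\varphi$ is $\theta$-psh on $f^{-1}(A^\circ)$. By (a) it extends to a $\theta$-psh function on $V'$. By Corollary~\ref{cor:bounded}, it is bounded below on a dense open subset of $V$.

On the other hand, let $v\in V$ be a point over $\Delta$. By Lemma~\ref{lem:frame} we may use $f^*e$ as a frame near $v$. Then \eqref{eq:metric} gives
$$ \varphi = \Phi-2\pi\,y^tY^{-1}y \leq \Psi+\epsilon\log|t|. $$
Since $\Psi$ is bounded above near $v$, the function $\varphi$ tends to $-\infty$ at $v$. This is a contradiction.
\end{proof}

We can now prove Theorem~\ref{thm:criterion}.

\begin{proof}
Suppose that $\BEff(X)$ is polyhedral. Then so is its linear image $\BEff(X)|_V$. The inverse image $K$ of the latter in the vector space with basis $\theta,\lambda,\delta$ is again polyhedral. Since $f$ is dominant, the divisors $\pi^{-1}(\Delta)$ and $D_{\bf a}$ pull back to effective divisors on $V$, so $K$ satisfies the hypothesis of Corollary~\ref{cor:tangent}. Hence $\theta-\epsilon\delta\in K$ for some $\epsilon>0$, contradicting Proposition~\ref{prop:notpsef}.
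\end{proof}

\begin{remark}
The proof uses no information about the divisors in $X\setminus V$, nor a description of $N(X)$. This is why it applies to Severi varieties and Hilbert schemes, whose boundary divisors we never have to list.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Effective divisors on moduli spaces}
\label{sec:moduli}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:main}. Let $g\geq 4$, and let $S\subset\BM_g$ be the open set of irreducible curves with at most one node and no non-trivial automorphism. It is smooth and carries a universal curve, and the nodal curves form a smooth prime divisor $\Delta$. Let $J^d\to S$ be the relative Picard scheme of degree $d$, and let $A = J^0$. The rule $M\mapsto M^{2g-2}\otimes\omega^{-d}$ defines a morphism $J^d\to A$ over $S$, which is finite and surjective over $S^\circ$. It is therefore enough to verify (a) and (b) for a morphism $V\to J^d$.

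\begin{lemma}
The family $A\to S$ satisfies \textup{(H1)} and \textup{(H2)}.
\end{lemma}

\begin{proof}
Consider the normalization of the closure of the Torelli image of $M_g$ in the Satake compactification of $A_g$. It is projective and contains $M_g$ as an open set, whose complement has codimension at least two for $g\geq 3$. For $g\geq 4$ the curves with automorphisms also have codimension at least two. See \cite[Chapter 2]{HarrisMorrison} for both facts. So a psh function on $S^\circ$ extends to a compact connected space and is constant.

Removing a locus of codimension two from the moduli stack does not change its fundamental group. Hence the monodromy group over $S^\circ$ is $\operatorname{Sp}_{2g}(\bbZ)$, which gives (H2).
\end{proof}

Theorem~\ref{thm:criterion} is thus available. Below, when an open set $V$ is described in a space that may not be normal, we mean its inverse image in the normalization $X$.

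\subsection{Line bundles and vector bundles}

The normal projective variety $\BP_{d,g}$ contains $J^d$ as an open subset \cite{Caporaso}. We take $V = J^d$, and (a) and (b) are clear.

The space $\BU_g(d,r)$ is an irreducible projective variety over $\BM_g$. Its fiber over a curve in $S$ is the moduli space of semistable torsion-free sheaves of degree $d$ and rank $r$ on that curve \cite{Pandharipande}. Let $V$ consist of all points over $S^\circ$ together with the stable vector bundles over $\Delta$. This set is open, and it parameterizes only locally free sheaves. Hence the determinant defines a morphism $V\to J^d$. Over $S^\circ$ it is proper and surjective, which gives (a). Stable bundles of every rank and degree exist on an irreducible nodal curve of genus at least two, which gives (b).

\subsection{Marked points and stable maps}

Consider a nodal curve $C'$ obtained from a curve $C\in S$ by attaching trees of rational curves at smooth points $x_i$. Such curves form an open set in any family of prestable curves. Indeed, the conditions are that the stabilization lies in $S$ and that there is at most one non-separating node. If $M$ is a line bundle of degree $d$ on $C'$, with total degree $d_i$ on the tree at $x_i$, put
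$$ \overline M = M|_C\Big(\sum_i d_ix_i\Big)\in J^d. $$
This construction works in families. If $c: C'\to C$ is the contraction, then $\overline M$ is the determinant of the perfect complex $Rc_*M$.

In $\BM_{g,n}/G$, let $V$ be the locus where the underlying curve has this form, and send $(C';p_1,\ldots,p_n)$ to $\overline M$ for $M = \OO(p_1+\cdots+p_n)$. The set $V$ contains the whole inverse image of $S^\circ$, so $V\to J^n$ is proper over $S^\circ$. It is surjective there by Jacobi inversion, because $n\geq g$. Condition (b) is clear.

For $d\geq g+1$, the maps $\phi: C\to\bbP^r$ with $C$ smooth and $H^1(C,\phi^*\OO(1)) = 0$ form an irreducible open subset of $\BM_g(\bbP^r,d)$. The main component is by definition its closure. Let $V$ be the locus in this component where the domain has the above form, and send $\phi$ to $\overline M$ for $M = \phi^*\OO(1)$. Again $V\to J^d$ is proper over $S^\circ$. On every curve in $S$, a general line bundle of degree $d\geq g+1$ is non-special and generated by two sections. For smooth curves this shows that the morphism is dominant, hence surjective over $S^\circ$. For a nodal curve it provides a map to $\bbP^r$ that deforms along with the curve, because $H^1$ vanishes. That map is a point of $V$ over $\Delta$.

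\subsection{Severi varieties and Hilbert schemes}

Let $d\geq 2g+1$, so that every $(C,M)\in J^d$ has $M$ non-special and very ample. Let $P\to J^d$ be the smooth proper morphism whose fiber over $(C,M)$ is the projective space of linear maps
$$ H^0(C,M)^\vee\longrightarrow\bbC^{r+1}. $$
We regard its points as projections of the curve $C$, embedded by $|M|$, to $\bbP^r$. For $r\geq 4$, let $V\subset P$ be the open set of projections that embed $C$. For $r=2$, let $V$ be the open set of projections that are defined on all of $C$ and are birational onto their image. In both cases $V$ meets every fiber of $P$, which gives (b).

Taking the image curve maps $V$ to the Hilbert scheme or to the Severi variety, that is, to the closure of the locus of integral plane curves of degree $d$ and geometric genus $g$. The image curve determines $C$ and its map up to finitely many partial normalizations, and determines them uniquely when $C$ is smooth. So the morphism is quasi-finite and birational onto the variety in question. By Zariski's main theorem it identifies $V$ with an open subset of the normalization $X$.

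To verify (a) we take $V' = P|_{S^\circ}$ and show that the complement of $V$ has codimension at least two in each fiber over a smooth curve. A projection fails to embed $C$ exactly when its center meets the secant variety, which has dimension three. This happens in codimension at least $r-2$, which settles the case $r\geq 4$.

Let $r=2$. For $x\in C$ let $\Sigma_x$ be the cone over $C$ with vertex $x$, and let $Z_x$ be the set of projections whose center meets $\Sigma_x$. Since $\Sigma_x$ is an irreducible surface, $Z_x$ is an irreducible proper closed subset of the fiber. A projection outside $V$ either has a base point on $C$ or factors through a cover of degree at least two. In the second case it contracts a subscheme of length two containing $x$. Either way it lies in $Z_x$, for every $x$. As the secant variety is a threefold, there are points $x,x'$ with $\Sigma_x\neq\Sigma_{x'}$. A general center through a point of $\Sigma_x\setminus\Sigma_{x'}$ misses $\Sigma_{x'}$, so $Z_x\not\subset Z_{x'}$. Hence $Z_x\cap Z_{x'}$ has codimension at least two.

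\medskip

In all cases Theorem~\ref{thm:criterion} shows that $\BEff(X)$ is not polyhedral. By Lemma~\ref{lem:lift} this closed cone contains no line, so it is spanned by its extremal rays, and there must be infinitely many of them. The effective cone of a Mori dream space is polyhedral \cite[Proposition 1.11]{HuKeel}. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{BBHJ}

\bibitem[BFV]{BFV} G.~Bini, C.~Fontanari and F.~Viviani, \emph{On the birational geometry of the universal Picard variety}, Int. Math. Res. Not. (2012).

\bibitem[BL]{BirkenhakeLange} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

\bibitem[BBHJ]{BBHJ} A.~Botero, J.~I.~Burgos Gil, D.~Holmes and R.~de Jong, \emph{Rings of Siegel--Jacobi forms of bounded relative index are not finitely generated}, Duke Math. J. 173 (2024).

\bibitem[Br]{Braun} L.~Braun, \emph{The moduli space of stable rational curves with seven marked points is not a Mori Dream Space}, arXiv:2611.41144.

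\bibitem[Ca]{Caporaso} L.~Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994).

\bibitem[CLTU]{CLTU} A.-M.~Castravet, A.~Laface, J.~Tevelev and L.~Ugaglia, \emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine Angew. Math. 800 (2023).

\bibitem[CC]{ChenCoskun} D.~Chen and I.~Coskun, \emph{Extremal effective divisors on $\overline{\mathcal M}_{1,n}$}, Math. Ann. 359 (2014).

\bibitem[Ch]{Choi} D.~Choi, \emph{Extremal effective cycles and nef line bundles on $\overline{M}_{g,n}$}, arXiv:2606.25576.

\bibitem[CHS]{CHS} I.~Coskun, J.~Harris and J.~Starr, \emph{The effective cone of the Kontsevich moduli space}, Canad. Math. Bull. 51 (2008).

\bibitem[De]{Demailly} J.-P.~Demailly, \emph{Singular Hermitian metrics on positive line bundles}, in: Complex algebraic varieties (Bayreuth, 1990), Lecture Notes in Math. 1507, Springer, 1992.

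\bibitem[Fal]{Faltings} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem[FC]{FaltingsChai} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FV]{FarkasVerra} G.~Farkas and A.~Verra, \emph{The classification of universal Jacobians over the moduli space of curves}, Comment. Math. Helv. 88 (2013).

\bibitem[Fay]{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[GR]{GrauertRemmert} H.~Grauert and R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956).

\bibitem[HM]{HarrisMorrison} J.~Harris and I.~Morrison, \emph{Moduli of curves}, Springer, 1998.

\bibitem[HS]{HindrySilverman} M.~Hindry and J.~Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. 93 (1988).

\bibitem[HK]{HuKeel} Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

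\bibitem[KM]{KeelMcKernan} S.~Keel and J.~McKernan, \emph{Contractible extremal rays on $\overline{M}_{0,n}$}, in: Handbook of moduli, Vol. II, International Press, 2013.

\bibitem[MV]{MeloViviani} M.~Melo and F.~Viviani, \emph{The Picard group of the compactified universal Jacobian}, Doc. Math. 19 (2014).

\bibitem[Mo]{Mok} N.~Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. 52, Part 2, Amer. Math. Soc., 1991.

\bibitem[Mu1]{Mullane17} S.~Mullane, \emph{On the effective cone of $\overline{\mathcal M}_{g,n}$}, Adv. Math. 320 (2017).

\bibitem[Mu2]{Mullane21} S.~Mullane, \emph{Non-polyhedral effective cones from the moduli space of pointed curves}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[Na]{Namikawa} Y.~Namikawa, \emph{A new compactification of the Siegel space and degeneration of abelian varieties I, II}, Math. Ann. 221 (1976).

\bibitem[Pa]{Pandharipande} R.~Pandharipande, \emph{A compactification over $\overline{M}_g$ of the universal moduli space of slope-semistable vector bundles}, J. Amer. Math. Soc. 9 (1996).

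\bibitem[SSV]{SSV} N.~Sibony, A.~Soldatenkov and M.~Verbitsky, \emph{Rigid currents on compact hyperk\"ahler manifolds}, preprint, 2023.

\end{thebibliography}

\end{document}
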